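\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\TV}{{\rm TV}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[Cutoff for non-reversible exchange models]{Cutoff profile of
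non-reversible exchange models\\ with general splitting laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dynamics in which two neighboring sites pool their energy and
split it according to a random fraction $U$. The law of $U$ is only required to
have a mildly regular density. On the discrete torus it may be biased and may
depend on the direction of the edge, so that the process is in general not
reversible and its stationary measure is not explicit. We prove total variation
cutoff in every dimension, with a window of diffusive order and a Gaussian
profile which depends on the splitting laws only through $\E[U(1-U)]$. The same
holds on the segment for unbiased laws. From the flat configuration, instead,
mixing is gradual, and its profile does not depend on the splitting laws at all.
The main step is a regularity estimate, uniform in the volume, which converts
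weak convergence of Fourier modes into convergence of total variation distances.
\end{abstract}

\maketitle

\section{Introduction}

Proposed by Kipnis, Marchioro and Presutti \cite{KMP} as a model of heat
conduction, the KMP process is a basic example of conservative dynamics with a
continuous state space. Each site of a graph carries some energy. At
exponential times the two endpoints of an edge pool their energies; the first
takes a random fraction $U$ of the total, and the second takes the rest.

In the original model $U$ is uniform. More generally, if $U$ has a symmetric
Beta law, the process is a Gibbs sampler for a Dirichlet distribution. This is
an exceptional situation: no other law is reversible with respect to a product
measure \cite{CLL20}, and for other laws no formula for the stationary measure
is known in general. Such laws arise in models of energy transport \cite{GKS} and
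of wealth redistribution \cite{CRR}. It is natural to ask whether the sharp
mixing behavior of the Gibbs sampler is universal within this class.

Results in total variation (TV) have so far concerned reversible models. For
uniform $U$, mixing times were estimated up to constants by Randall and Winkler
\cite{RWa,RWb} in dimension one, and by Smith \cite{Smith} on the complete graph.
The closest work to ours is that of Caputo, Labb\'e and Lacoin \cite{CLL20}, who
proved cutoff on the segment for ${\rm Beta}(\alpha,\alpha)$ laws with
$\alpha\ge1$. They left open both the case $\alpha<1$ and an upper bound of
diffusive order on the cutoff window. Their proof relies on monotonicity and on
the FKG and censoring inequalities; see \cite{CLL22,LP} for related
one-dimensional Gibbs samplers. For general splitting laws, the known results
measure convergence in weaker senses: Wasserstein contraction on the segment
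\cite{GKS}, spectral gaps on polynomials \cite{KQS,CQS26}, and Wasserstein cutoff
on the complete graph \cite{CQS25}.

More is known for the symmetric exclusion process. Its Gaussian cutoff profile
was found by Lacoin \cite{Lacoin} on the circle, and recent preprints treat the
profile on tori \cite{Chen} and cutoff on more general networks \cite{HKS}. That
process is reversible, and its equilibrium is uniform.

In this paper we determine the TV cutoff profile for all splitting laws with a
mildly regular density, on tori of any dimension and, for unbiased laws, on the
segment. To the best of our knowledge, TV cutoff was not known for any of these
models with a non-explicit stationary measure.

Since the stationary density is unknown, we compare two copies of the process
directly. By linearity, the difference of two copies driven by the same updates
can be studied through second moments alone. We show that the microscopic part of
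this difference dies out by itself, and that a small macroscopic part can be
removed by an almost undetectable change of the splitting variables. Hence only
the slow Fourier modes contribute to the TV distance, and these modes satisfy a
central limit theorem.

\section{Models \& main results}\label{sec:results}

We consider two geometries $(V,E)$, with oriented edges $e=(x,y)$ and $n=|V|=N^d$.
\begin{itemize}
\item \emph{The torus}: $V=(\Z/N\Z)^d$, with $d\ge1$ fixed. The edge
$e=(x,x+\mathbf e_i)$ carries a law $\nu_e=\nu_i$ on $[0,1]$, for $i=1,\dots,d$.
\item \emph{The segment}: $d=1$ and $V=\{1,\dots,N\}$. Each edge $e=(x,x+1)$
carries a law $\nu_e=\nu_1$ with mean $1/2$.
\end{itemize}

\subsection{The exchange process}
Each edge $e=(x,y)$ rings at rate one. When it does, an independent variable
$U\sim\nu_e$ is drawn, and
\begin{equation}\label{eq:update}
(\eta(x),\eta(y))\longmapsto\big(U s_e(\eta),\,(1-U)s_e(\eta)\big),
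\qquad s_e(\eta):=\eta(x)+\eta(y).
\end{equation}
This defines a Markov process on
$\Omega:=\{\eta\in[0,\infty)^V:\sum_x\eta(x)=n\}$, with generator $\cL$ and
transition kernel $P_t$. Under the assumption below it has a unique stationary
measure $\pi$; see Section \ref{sec:lyap}.

\subsection{Asymptotic framework and examples}
The laws $\nu_i$ are fixed and $N\to\infty$. Constants $c,C>0$ depend only on $d$
and on the laws, unless we say otherwise, and estimates are meant for $N$ large.

\begin{assumption}[Regular splitting laws]\label{ass}
Each $\nu_i$ has a density $f_i$, extended by zero to $\R$, which is bounded away
from zero on some interval and satisfies, for some $\vartheta\in(0,1]$,
\begin{equation}\label{eq:holder}
\int_\R|f_i(u+h)-f_i(u)|\dd u\le C|h|^\vartheta,\qquad h\in\R .
\end{equation}
\end{assumption}

This assumption is in force throughout. It holds for every density of bounded
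variation, and for every ${\rm Beta}(\alpha,\alpha')$ law with $\alpha,\alpha'>0$.
Some regularity is needed: for $U\equiv1/2$ one obtains the Averaging process,
whose stationary measure is a Dirac mass. We set
\[
m_i:=\int u\,\nu_i({\rm d}u),\qquad
\beta_i:=\int u(1-u)\,\nu_i({\rm d}u)\in(0,1/4),
\]
and write $m_e,\beta_e$ for the values attached to the edge $e$.

On the torus, for $p\in\Z^d\cap(-N/2,N/2]^d$ with $p\ne0$, let
\[
\varphi_p(x):=n^{-1/2}e^{2\pi{\rm i}\,p\cdot x/N},\qquad
\lambda_p:=\sum_{i=1}^d\big(1-\cos(2\pi p_i/N)\big).
\]
On the segment, for $1\le p\le N-1$, let
\[
\varphi_p(x):=\sqrt{2/N}\,\cos\big(\pi p(x-\tfrac12)/N\big),\qquad
\lambda_p:=1-\cos(\pi p/N).
\]
Sums over $p$ always exclude $p=0$. We write
$\hat\eta(p):=\sum_x\eta(x)\overline{\varphi_p(x)}$ and
\[
v_p:=\E_\pi|\hat\eta(p)|^2,\qquad \gamma:=\min_p\lambda_p\asymp N^{-2},\qquad
\trel:=\frac1\gamma,\qquad \tmix:=\frac{\trel}2\log n .
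\]
Thus $\trel$ is the relaxation time of the mean energy profile.

\subsection{Mixing of the exchange process}\label{sec:mixing}
Let $\mathbf d^{\eta}(t):=\|P_t(\eta,\cdot)-\pi\|_\TV$, and recall that
$\erf(z)=\frac2{\sqrt\pi}\int_0^ze^{-u^2}\dd u$. The initial condition enters our
main result only through the amplitude of its slowest modes,
\[
\rho(\eta):=\Big(\sum_{|p|=1}\frac{|\hat\eta(p)|^2}{n\,v_p}\Big)^{1/2}.
\]

\begin{theorem}[Cutoff profile]\label{th:cutoff}
In both geometries, for every $w\in\R$,
\begin{equation}\label{eq:profile}
\lim_{N\to\infty}\ \sup_{\eta\in\Omega}\
\Big|\,\mathbf d^\eta(\tmix+w\,\trel)
-\erf\Big(\frac{e^{-w}\rho(\eta)}{\sqrt8}\Big)\Big|=0 .
\end{equation}
Moreover, $c\le\sup_\eta\rho(\eta)\le C$. Hence the worst-case distance has cutoff
at $\tmix$, with a window of exact order $\trel$. If all the $\beta_i$ equal
$\beta$, then, with $\alpha:=2\beta/(1-4\beta)$,
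\begin{equation}\label{eq:worst}
\lim_{N\to\infty}\ \sup_{\eta\in\Omega}\mathbf d^\eta(\tmix+w\,\trel)
=\erf\Big(\frac{\sqrt{d\,\alpha}}2\,e^{-w}\Big).
\end{equation}
\end{theorem}

For a symmetric Beta law, the number $\alpha$ in \eqref{eq:worst} is its
parameter. On the segment, the theorem therefore contains the TV cutoff of
\cite{CLL20} and covers the two cases left open there.

\begin{remark}
The variances $v_p$ depend on the laws only through $\beta_1,\dots,\beta_d$; see
Lemma \ref{lem:moments}. In particular, a bias $m_i\neq1/2$ on the torus has no
effect on the profile. Such a bias does make the process non-reversible, since
$\cL$ then has non-real eigenvalues; see \eqref{eq:mean}.
\end{remark}

Starting from the flat configuration $\ind$, there is no cutoff. Let
\[
D(\tau):=\Big\|\bigotimes_p\cN\big(0,1-e^{-2\tau|p|^2}\big)
-\bigotimes_p\cN(0,1)\Big\|_\TV,\qquad\tau>0,
\]
where $p$ ranges over $\Z^d\setminus\{0\}$ for the torus, and over the positive
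integers for the segment. The squared Hellinger distances between the factors are
summable, locally uniformly in $\tau$. Hence $D$ is continuous, with values in
$(0,1)$.

\begin{theorem}[No cutoff from the flat state]\label{th:flat}
For every $\tau>0$, we have $\mathbf d^{\ind}(\tau\,\trel)\to D(\tau)$.
\end{theorem}

The proofs of both theorems are deferred to Section \ref{sec:proofs}.

\subsection{A regularity estimate}\label{sec:reg}
Both results follow from the fact that, after a short diffusive time, the law of
the process depends on its starting point only through the slow modes. Define the
squared $H^{-1}$-norm
\[
H(\zeta):=\sum_p\frac{|\hat\zeta(p)|^2}{2\lambda_p},\qquad \zeta\in\R^V .
\]
We call a sequence of functions $R_N:\Omega\to[0,\infty)$ \emph{negligible} if
$\E_\pi R_N\to0$.

\begin{theorem}[Regularity in total variation]\label{th:reg}
There are $c,C>0$ with the following property. For every $\delta\in(0,1)$ there is
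a negligible $R_N$ such that, for all $\eta,\eta'\in\Omega$ and $\zeta=\eta'-\eta$,
\begin{multline}\label{eq:reg}
\|P_{3\delta\trel}(\eta,\cdot)-P_{3\delta\trel}(\eta',\cdot)\|_\TV\\
\le C\sqrt\delta+\frac C\delta\Big(\sum_pe^{-c\delta|p|^2}|\hat\zeta(p)|^2
+\frac{(\log N)^d}{nN^2}H(\zeta)\Big)^{1/2}+R_N(\eta).
\end{multline}
\end{theorem}

\subsection{Organization of the paper}
Section \ref{sec:second} collects the second moment estimates. In Section
\ref{sec:stationary} we derive a central limit theorem and a negative moment bound
for $\pi$. Theorem \ref{th:reg} is proved in Section \ref{sec:coupling}, and the
mixing results in Section \ref{sec:proofs}.

\section{Second moment estimates}\label{sec:second}

The rule \eqref{eq:update} is linear, so it defines a process $\zeta_t$ on all of
$\R^V$. Two copies are \emph{synchronously coupled} if they use the same rings and
the same splitting variables. Their difference is then a copy of $\zeta_t$ with
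zero sum.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and
scalar product of functions on $V$ or on $E$. For $e=(x,y)$, let
$\nabla_e f:=f(y)-f(x)$ and $b_e:=\delta_y-\delta_x$. In both geometries, the
$\varphi_p$ form an orthonormal basis of the zero-sum functions, their gradients
are orthogonal, and
\begin{equation}\label{eq:basis}
\|\nabla\varphi_p\|^2=2\lambda_p,\qquad
|\nabla_e\varphi_p|^2\le\frac{C\lambda_p}n,\qquad
\lambda_p\asymp\frac{|p|^2}{N^2},\qquad \sum_p\frac1{\lambda_p}\le CnN .
\end{equation}
Also, $\lambda_p=\gamma$ if $|p|=1$, and $\lambda_p\ge2\gamma$ otherwise.

\subsection{A Lyapunov function}\label{sec:lyap}
An update at $e=(x,y)$ with $U=u$ maps $\zeta$ to $\zeta+F_e(\zeta,u)\,b_e$, where
$F_e(\zeta,u):=(1-u)\zeta(x)-u\zeta(y)$. The second moment of this flux is
\begin{equation}\label{eq:q}
q_e(\zeta):=\int F_e(\zeta,u)^2\,\nu_e({\rm d}u)
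=(1-m_e)\zeta(x)^2+m_e\zeta(y)^2-\beta_e\,s_e(\zeta)^2 .
\end{equation}
The mean of $\zeta_t$ evolves as the law of a walk which crosses $e$ forwards at
rate $1-m_e$ and backwards at rate $m_e$. Hence
\begin{equation}\label{eq:mean}
\E\,\hat\zeta_t(p)=e^{-\kappa_pt}\,\hat\zeta_0(p),
\end{equation}
where $\kappa_p=\lambda_p+{\rm i}\sum_i(1-2m_i)\sin(2\pi p_i/N)$ on the torus, and
$\kappa_p=\lambda_p$ on the segment. Consequently,
\begin{equation}\label{eq:mode}
\cL|\hat\zeta(p)|^2=-2\lambda_p|\hat\zeta(p)|^2
+\sum_e|\nabla_e\varphi_p|^2\,q_e(\zeta).
\end{equation}
Set $\beta_*:=\frac1d\min_i\beta_i$ and $\cE(\zeta):=H(\zeta)+\beta_*\|\zeta\|^2$.
For zero-sum $\zeta$,
\begin{equation}\label{eq:equiv}
c\|\zeta\|^2\le H(\zeta)\le\cE(\zeta)\le CH(\zeta)\le C'N^2\|\zeta\|^2 .
\end{equation}
On the segment, contraction of $H$ under the synchronous coupling goes back to
\cite{GKS}.

\begin{lemma}\label{lem:lyap}
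For all $\zeta\in\R^V$,
\begin{equation}\label{eq:LH}
\cL H(\zeta)\le\frac1n\Big(\sum_x\zeta(x)\Big)^2-\beta_*\sum_es_e(\zeta)^2 .
\end{equation}
If $\zeta$ has zero sum, then $\cL\cE(\zeta)\le-\beta_*\|\zeta\|^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:mode},
$\cL H(\zeta)=-\sum_p|\hat\zeta(p)|^2+\sum_eH(b_e)\,q_e(\zeta)$.
The number $H(b_e)$ is the effective resistance of $e$. It equals $1$ on the
segment. On the torus it equals $(n-1)/(dn)$, by symmetry and because
$\sum_eH(b_e)=n-1$. Thus $H(b_e)\le1/d$, and \eqref{eq:q} gives
\[
\sum_eH(b_e)\,q_e(\zeta)\le\frac1d\sum_eq_e(\zeta)
\le\|\zeta\|^2-\beta_*\sum_es_e(\zeta)^2 .
\]
Parseval's identity now yields \eqref{eq:LH}. For the last claim, combine
\eqref{eq:LH} with
\[
\cL\|\zeta\|^2=\sum_{e=(x,y)}\big[(1-2\beta_e)s_e(\zeta)^2-\zeta(x)^2-\zeta(y)^2\big]
\le\sum_es_e(\zeta)^2-\|\zeta\|^2 .\qedhere
\]
\end{proof}

A stationary measure exists by compactness. By Lemma \ref{lem:lyap} and
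\eqref{eq:equiv}, the difference of two synchronously coupled copies tends to zero
in $L^2$. Hence $\pi$ is unique, and $P_t(\eta,\cdot)\to\pi$ weakly for every
$\eta$. On the torus, uniqueness implies that $\pi$ is translation invariant.

We shall need real coordinates for the slow modes. On the segment, let
$X_p(\eta):=\hat\eta(p)$. On the torus, for each pair $\{p,-p\}$ with $|p|<N/2$,
choose a representative $p$, independently of $N$, and let
$X_p:=\sqrt2\,{\rm Re}\,\hat\eta(p)$ and $X_{-p}:=\sqrt2\,{\rm Im}\,\hat\eta(p)$.

\begin{lemma}[Moments at equilibrium]\label{lem:moments}
We have $\E_\pi\eta(x)=1$, $\E_\pi\eta(x)^2\le C$, $c\le v_p\le C$ and
$\E_\pi H\le CnN$. Under $\pi$, the variables $X_p$ are centered and uncorrelated,
with variances $v_p$. These variances depend on the laws only through the
$\beta_i$. If all the $\beta_i$ equal $\beta$, then $v_p=n/(\alpha n+1)$, with
$\alpha=2\beta/(1-4\beta)$.
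\end{lemma}

\begin{proof}
The means are identified by \eqref{eq:mean}. We first note that the second moments
solve closed linear equations whose coefficients involve only the $\beta_i$. On the
segment this holds for the full matrix $\E[\eta_t(x)\eta_t(y)]$, because $m_1=1/2$.
On the torus it holds for the vector $(\E|\hat\eta_t(p)|^2)_p$. Indeed, in
\eqref{eq:mode} the factor $|\nabla_e\varphi_p|$ depends only on the direction $i$
of $e$, and
\[
\sum_{e\parallel\mathbf e_i}q_e(\eta)
=\|\eta\|^2-\beta_i\sum_{e\parallel\mathbf e_i}s_e(\eta)^2
\]
is an affine function of the $|\hat\eta(p)|^2$. Letting $t\to\infty$ shows that
$v_p$ depends only on the $\beta_i$.

If all the $\beta_i$ equal $\beta$, we may thus compute these moments for the
${\rm Beta}(\alpha,\alpha)$ law, which has the same $\beta$. For that law, $\eta/n$
is Dirichlet distributed at equilibrium, and $\eta$ has covariance
$\frac n{\alpha n+1}(\ind_{x=y}-\frac1n)$. This gives the formula for $v_p$, and all
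the claims on second moments for the segment.

On the torus, integrating \eqref{eq:LH} against $\pi$ gives
$\beta_*\sum_e\E_\pi s_e^2\le n$. By translation invariance,
$\E_\pi\eta(x)^2\le C$ and the $X_p$ are uncorrelated with variances $v_p$. Let
$\chi_i:=\E_\pi q_e$ for $e\parallel\mathbf e_i$. Since
${\rm Var}(\nu_i)\,s_e^2\le q_e\le s_e^2$ on $\Omega$, we have $c\le\chi_i\le C$.
Integrating \eqref{eq:mode} gives
\[
v_p=\frac1{\lambda_p}\sum_i\chi_i\big(1-\cos(2\pi p_i/N)\big),
\]
which is a convex combination of the $\chi_i$. In both geometries, the bound on
$\E_\pi H$ follows from \eqref{eq:basis}.
\end{proof}

\subsection{The noise in the synchronous coupling}
Let $\zeta_0$ be deterministic with zero sum, and write $\zeta_t=z_t+\xi_t$ with
$z_t:=\E\zeta_t$. This splitting, together with a Duhamel formula for the variance
of the noise $\xi_t$, was used for the Averaging process in \cite{QS}. Here
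\eqref{eq:mode} and \eqref{eq:basis} give
\begin{equation}\label{eq:duhamel}
\E|\hat\xi_t(p)|^2\le\frac{C\lambda_p}n\int_0^te^{-2\lambda_p(t-r)}\,
\E\|\zeta_r\|^2\dd r .
\end{equation}
Lemma \ref{lem:lyap} allows us to close this inequality.

\begin{lemma}[Long times]\label{lem:noise}
For $0\le t\le N^2(\log N)^2$ and all $p$,
\begin{align}
\int_0^te^{2\gamma r}\,\E\|\zeta_r\|^2\dd r
&\le C\int_0^te^{2\gamma r}\|z_r\|^2\dd r,\label{eq:noise1}\\
\E|\hat\xi_t(p)|^2&\le\frac{C\lambda_p}n\,e^{-2\gamma t}(1+\gamma t)\,H(\zeta_0).
\label{eq:noise2}
\end{align}
\end{lemma}

\begin{proof}
Call $I$ and $Z$ the integrals on the left and on the right of \eqref{eq:noise1},
and let $g(r):=\E\,\cE(\xi_r)=\E\,\cE(\zeta_r)-\cE(z_r)$. Since $\cL\cE$ is a
quadratic form and $\xi_r$ is centered,
\[
\E\,\cL\cE(\zeta_r)=\cL\cE(z_r)+\E\,\cL\cE(\xi_r)\le-\beta_*\E\|\xi_r\|^2 .
\]
By \eqref{eq:mean}, $-\frac{\rm d}{{\rm d}r}\cE(z_r)\le C\|z_r\|^2$. Hence
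$g'\le-\beta_*\E\|\xi_r\|^2+C\|z_r\|^2$.

Fix a constant $K$ such that $2\gamma(\frac1{2\lambda_p}+\beta_*)\le\beta_*/2$ for
$|p|>K$. Using \eqref{eq:duhamel} for the finitely many remaining modes, we get,
for $r\le t$,
\[
2\gamma g(r)\le\frac{\beta_*}2\E\|\xi_r\|^2+C\sum_{|p|\le K}\E|\hat\xi_r(p)|^2
\le\frac{\beta_*}2\E\|\xi_r\|^2+\frac{C\gamma}ne^{-2\gamma r}I .
\]
Now integrate $(e^{2\gamma r}g)'$ over $[0,t]$, using $g(0)=0\le g(t)$. This gives
\[
I-Z=\int_0^te^{2\gamma r}\,\E\|\xi_r\|^2\dd r\le CZ+\frac{C\gamma t}nI .
\]
Since $\gamma t/n\to0$, \eqref{eq:noise1} follows. Finally,
\[
Z=\sum_p|\hat\zeta_0(p)|^2\int_0^te^{-2(\lambda_p-\gamma)r}\dd r
\le C(1+\gamma t)H(\zeta_0),
\]
so \eqref{eq:noise2} follows from \eqref{eq:duhamel} and \eqref{eq:noise1}.
\end{proof}

\begin{lemma}[Short times]\label{lem:short}
Fix $\delta\in(0,1)$ and let $t=\delta\trel$. For $N$ large, depending on $\delta$,
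\[
\E\,\cE(\zeta_t)\le CN^2\sum_pe^{-c\delta|p|^2}|\hat\zeta_0(p)|^2
+\frac{C(\log N)^d}nH(\zeta_0).
\]
\end{lemma}

\begin{proof}
Let $K=\log N$. Lemma \ref{lem:lyap} gives
$\int_0^\infty\E\|\zeta_r\|^2\dd r\le CH(\zeta_0)$. Hence, by \eqref{eq:duhamel},
for $r\ge t/2$,
\[
\sum_{|p|\le K}\frac{\E|\hat\zeta_r(p)|^2}{2\lambda_p}
\le H(z_{t/2})+\frac{CK^d}nH(\zeta_0)=:Q .
\]
The modes with $|p|>K$ contribute at most $C(N/K)^2\|\zeta\|^2$ to $\cE(\zeta)$.
Thus the nonincreasing function $g(r):=\E\,\cE(\zeta_r)$ satisfies
\[
g'\le-\beta_*\E\|\zeta_r\|^2\le-c(K/N)^2(g-CQ)\qquad\text{on }[t/2,t].
\]
It follows that $g(t)\le CQ+e^{-c\delta K^2}g(0)$. To conclude, note that
$e^{-c\delta K^2}\le1/n$, and bound $H(z_{t/2})$ by \eqref{eq:mean} and
\eqref{eq:basis}.
\end{proof}

\section{Properties of the stationary measure}\label{sec:stationary}

\subsection{Gaussian fluctuations}
We first prove a law of large numbers, by approximating a stationary configuration
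with a bounded field of finite range of dependence.

\begin{lemma}\label{lem:lln}
We have
\begin{gather}
\lim_{N\to\infty}\ \sup_{a\in[-1,1]^E}
\E_\pi\Big|\frac1n\sum_ea_e\big(q_e(\eta)-\E_\pi q_e\big)\Big|=0,\label{eq:lln}\\
\lim_{M\to\infty}\limsup_{N\to\infty}\
\frac1n\sum_x\E_\pi\big[\eta(x)^2\,\ind_{\eta(x)>M}\big]=0 .\label{eq:ui}
\end{gather}
\end{lemma}

\begin{proof}
Fix $T\ge1$. Couple synchronously a stationary copy $\eta_r$ and a copy
$\eta^\circ_r$ started from $\ind$. Applying \eqref{eq:noise1} conditionally on
$\eta_0$, we get
\[
\int_0^T\E\|\eta_r-\eta_r^\circ\|^2\dd r
\le C\int_0^T\sum_pv_p\,e^{-2\lambda_pr}\dd r
\le Cn\int_0^T\frac{{\rm d}r}{\sqrt r}.
\]
So there is a deterministic $r\le T$ with
$\E\|\eta_r-\eta_r^\circ\|^2\le Cn/\sqrt T$.

For $x\in V$, start from the set $\{x\}$ at time $r$ and go backwards in time,
adding both endpoints of each ringing edge which touches the current set. Call
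$S_x$ the set obtained at time $0$. The rings met in this exploration, with their
splitting variables, determine $\eta_r^\circ(x)$. Only the sites of $S_x$ can send
energy to $x$, so $\eta^\circ_r(x)\le|S_x|$. Moreover, $|S_x|$ is stochastically
dominated by a Yule process of rate $2d$ at time $T$. Hence, for some
$\ell=\ell(T)$, the field $\tilde\eta(x):=\eta_r^\circ(x)\ind_{|S_x|\le\ell}$
satisfies
\[
\E\|\eta_r-\tilde\eta\|^2\le Cn/\sqrt T .
\]
The variable $\tilde\eta(x)$ is bounded by $\ell$ and depends only on the edges
within distance $\ell$ of $x$. Thus $\frac1n\sum_ea_eq_e(\tilde\eta)$ has variance
at most $C_\ell/n$. By Cauchy--Schwarz and Lemma \ref{lem:moments},
\[
\frac1n\sum_e\E|q_e(\eta_r)-q_e(\tilde\eta)|\le CT^{-1/4}.
\]
Letting $N\to\infty$ and then $T\to\infty$ proves \eqref{eq:lln}. For
\eqref{eq:ui}, observe that $\eta_r(x)\le2|\eta_r(x)-\tilde\eta(x)|$ whenever
$\eta_r(x)>2\ell$.
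\end{proof}

\begin{proposition}\label{pr:clt}
Consider a subsequence along which $v_p\to\bar v_p$ for every $p$. Fix $K\ge1$ and
$\tau>0$, let $t=\tau\trel$, and let $(\eta_r)$ be stationary. Then, in law,
\begin{align}
\big(X_p(\eta_t-\E[\eta_t\mid\eta_0])\big)_{|p|\le K}&\longrightarrow
\bigotimes_{|p|\le K}\cN\big(0,\bar v_p(1-e^{-2\tau|p|^2})\big),\label{eq:clt1}\\
\big(X_p(\eta_0)\big)_{|p|\le K}&\longrightarrow
\bar\Gamma_K:=\bigotimes_{|p|\le K}\cN(0,\bar v_p).\label{eq:clt2}
\end{align}
\end{proposition}

\begin{proof}
We use the martingale central limit theorem \cite[Chapter VIII, \S3]{JS}. It
applies to square integrable martingales started at zero whose predictable
brackets converge in probability, at each time, to a continuous deterministic
function, and for which the expected sum of the squared jumps larger than $\eps$
tends to zero for each $\eps>0$. The limit is the Gaussian martingale with that
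bracket.

Fix real numbers $(a_p)_{|p|\le K}$; constants may now depend on them and on
$K,\tau$. For $r\le t$, let
\[
M_r:=\E\Big[\sum_{|p|\le K}a_pX_p(\eta_t)\,\Big|\,\eta_r\Big]
=\langle\psi_r,\eta_r\rangle .
\]
By \eqref{eq:mean}, $\psi_r$ is a deterministic combination of the $\varphi_p$,
$|p|\le K$, with bounded coefficients. Hence $|\nabla_e\psi_r|^2\le C/(nN^2)$. The
jumps of the martingale $M$ are $F_e\nabla_e\psi_r$, with $|F_e|\le s_e$, so the
condition on the jumps follows from \eqref{eq:ui}. Its bracket is
\[
\langle M\rangle_r=\int_0^r\sum_e(\nabla_e\psi_u)^2\,q_e(\eta_u)\dd u .
\]
By \eqref{eq:lln}, $\langle M\rangle_r-\E\langle M\rangle_r\to0$ in $L^1$. On the
other hand, by \eqref{eq:mean} and Lemma \ref{lem:moments},
\[
\E\langle M\rangle_r=\E M_r^2-\E M_0^2
=\sum_{|p|\le K}a_p^2\,v_p\big(e^{-2\lambda_p(t-r)}-e^{-2\lambda_pt}\big).
\]
Since $\lambda_p\trel\to|p|^2$, the theorem applies to $M-M_0$ on the time scale
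$\trel$ and gives \eqref{eq:clt1}. Finally, $\eta_t$ has law $\pi$ and
$\E M_0^2\le e^{-2\tau}\sum_pa_p^2v_p$. Letting $\tau\to\infty$ gives
\eqref{eq:clt2}.
\end{proof}

\subsection{A negative moment}
The last stage of our coupling requires that no energy be extremely small. To show
this we use the dual \emph{hidden parameter} process \cite{DFG,CQS25}, together with
a stopping time argument modeled on the one of Junk \cite{Junk} for directed
polymers.

\begin{lemma}\label{lem:neg}
There is $a>0$, independent of $N$, such that $\E_\pi[\eta(x)^{-a}]\le C$ for all
$x\in V$.
\end{lemma}

\begin{proof}
Let $\theta_t$ be the process in which an update at $(x,y)$ replaces both
$\theta(x)$ and $\theta(y)$ by $U\theta(x)+(1-U)\theta(y)$. This map is the
transpose of \eqref{eq:update}. Let $\theta_0$ be any probability vector, and set
$W_t:=\sum_x\theta_t(x)>0$. Reversing the order of the updates shows that $W_t$ has
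the law of $\langle\theta_0,\eta_t\rangle$ when $\eta_0=\ind$.

An update at $e$ changes $W$ by $(1-2U)\nabla_e\theta$, and
$\sum_e(1-2m_e)\nabla_e\theta=0$ in both geometries. Thus $W$ is a martingale,
bounded by $n$. Its limit $W_\infty$ has the law of $\langle\theta_0,\eta\rangle$
under $\pi$. By Lemma \ref{lem:moments}, $\E W_\infty=1$ and
$\E W_\infty^2\le C_0$, uniformly in $\theta_0$ and $N$.

Let $\omega:=1/(16C_0)$ and $\sigma:=\inf\{t:W_t\le\omega\}$. The Paley--Zygmund
inequality gives $\P(W_\infty\ge1/2)\ge4\omega$. Markov's inequality at time
$\sigma$ gives $\P(\sigma<\infty,\,W_\infty\ge1/2)\le2\omega$. Therefore
\[
\P(\sigma<\infty)\le1-2\omega .
\]

Next we bound the overshoot. Suppose that $W_\sigma\le\omega r$, with $r\le1/2$.
The jump at time $\sigma$ then has size at least $\omega/2$, so it occurs at an
edge with $|\nabla_e\theta|\ge\omega/2$. An update multiplies $W$ by at least
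$\min(U,1-U)$, so we must also have $\min(U,1-U)\le r$. By \eqref{eq:holder}, the
latter event has $\nu_e$-probability at most $Cr^\vartheta$. Counting the expected
number of such updates,
\[
\P(\sigma<\infty,\,W_\sigma\le\omega r)
\le Cr^\vartheta\,\E\int_0^\infty\|\nabla\theta_t\|^2\dd t
\le Cr^\vartheta\,{\rm Var}(W_\infty)\le Cr^\vartheta .
\]
In the second step we used that the bracket of $W$ grows at rate
$\sum_e(1-4\beta_e)(\nabla_e\theta)^2$. It follows that
$\E[W_\sigma^{-\vartheta/2};\sigma<\infty]\le C$. By H\"older's inequality, for a
small enough constant $a>0$,
\[
\E[W_\sigma^{-a};\sigma<\infty]
\le C^{2a/\vartheta}(1-2\omega)^{1-2a/\vartheta}\le1-\omega .
\]

Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which
$W\le\omega W_{\sigma_j}$. The bounds above apply again to the probability vector
$\theta_{\sigma_j}/W_{\sigma_j}$. By the strong Markov property,
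$\E[W_{\sigma_j}^{-a};\sigma_j<\infty]\le(1-\omega)^j$, and almost surely there is a
last finite $\sigma_j$. For that $j$ we have $W_\infty\ge\omega W_{\sigma_j}$.
Summing over $j$ gives $\E W_\infty^{-a}\le\omega^{-a-1}$. Now take
$\theta_0=\delta_x$.
\end{proof}

\section{Proof of the regularity estimate}\label{sec:coupling}

Throughout this section, $\delta\in(0,1)$ is fixed and
\[
t:=\delta\trel,\qquad L:=N^{1/(4d+24)},\qquad \eps:=e^{-L/5}.
\]
Constants do not depend on $\delta$. The coupling has three stages, each of
duration $t$. The first is the synchronous coupling, already analyzed in Lemma
\ref{lem:short}. The second brings the two copies within distance $\eps$, and the
third makes them equal.

\subsection{A controlled coupling}
We perturb the splitting variables of one copy so as to push it towards the other,
and then estimate the resulting change of law. This is the method of generalized
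couplings from the ergodic theory of stochastic PDEs; see \cite{HM,BKS}. The point
here is to obtain bounds which are uniform in $N$.

\begin{proposition}\label{pr:control}
There is a negligible $R_N$ with the following property. For all
$\eta,\eta'\in\Omega$, there is a random pair $(\eta_t,\eta_t')\in\Omega^2$ such
that $\eta_t$ has law $P_t(\eta,\cdot)$,
\begin{gather}
\|{\rm Law}(\eta'_t)-P_t(\eta',\cdot)\|_\TV\le C\sqrt\delta,\label{eq:cost}\\
\P\big(\|\eta'_t-\eta_t\|_1>\eps\big)
\le\frac{C\sqrt{\cE(\eta'-\eta)}}{\delta N}+R_N(\eta).\label{eq:close}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} By Assumption \ref{ass}, there are
$\ell,\varkappa\in(0,1)$ and points $u_i\in[\ell,1-\ell]$ such that
$f_i\ge\varkappa g_i$, where
\[
g_i(u):=\frac2\ell\cos^2\Big(\frac{\pi(u-u_i)}\ell\Big)\ind_{|u-u_i|\le\ell/2}.
\]
So we can sample $U\sim\nu_i$ together with a variable
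$B\sim{\rm Bernoulli}(\varkappa)$, in such a way that $U$ has density $g_i$ given
$B=1$.

For a pair $(\eta,\eta')$ with difference $\zeta=\eta'-\eta$, define the function on
edges
\[
J:=\sum_p\Big(\frac1{2\lambda_p}+\beta_*\Big)\hat\zeta(p)\,\nabla\varphi_p ,
\]
and let $J^L$ be the same sum restricted to $|p|\le L$. Then, for $u\in\R$,
\begin{equation}\label{eq:expand}
\cE(\zeta+ub_e)=\cE(\zeta)+2uJ_e+u^2\cE(b_e),\qquad\cE(b_e)\le C .
\end{equation}
Moreover, $J^L$ is orthogonal to $J-J^L$, and by \eqref{eq:basis},
\begin{equation}\label{eq:J}
\|J\|^2\asymp\cE(\zeta),\qquad\|J-J^L\|^2\le C(N/L)^2\|\zeta\|^2 .
\end{equation}
Call the pair \emph{active} if $H(\eta)\le nN^{3/2}$ and $e^{-L}<\cE(\zeta)\le N^2$.
For an active pair, set
\[
h:=k\,J^L,\qquad k:=\frac1{N\sqrt{\cE(\zeta)}+(N/L)^2},
\]
and otherwise set $h:=0$. In all cases $\|h\|\le C/N$, and in particular
$|h_e|\le\ell/2$.

The two copies use the same rings. When $e$ rings, we sample $(B,U)$. The first
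copy uses $U$ and the second uses $U':=U+Bh_e\in[0,1]$, with $h$ computed just
before the ring. The first copy is an exchange process. We denote by $\cA$ the
generator of the pair.

\smallskip
\emph{Step 2: the change of law.} Describe each ring by its mark $(e,B,U')$. The
earlier marks determine the current pair, because $U=U'-Bh_e$ can be recovered
inductively. The function $\sqrt{g_i}$ is Lipschitz with compact support, and the
ringing edge is uniform. Hence, given the earlier marks, the Hellinger affinity
between the law of the next mark and the unperturbed law of $(e,B,U)$ is at least
\[
1-\frac{C\|h\|^2}{|E|}\ge1-\frac C{N^2|E|}.
\]
Integrate out the marks starting from the last one, and average over their number,
which is Poisson with mean $|E|t$. The affinity between the perturbed and
unperturbed sequences of marks is then at least $e^{-Ct/N^2}\ge e^{-C\delta}$. Two
laws with affinity $A$ are at TV distance at most $\sqrt{1-A^2}$, which proves
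\eqref{eq:cost}.

\smallskip
\emph{Step 3: the drift.} For inactive pairs, $\cA\cE=\cL\cE\le0$. We claim that
\begin{equation}\label{eq:drift}
\cA\cE(\zeta)\le-c\,k\,\cE(\zeta)\qquad\text{for active pairs.}
\end{equation}
Write $s'_e:=s_e(\eta')$. An update at $e$ adds $(F_e(\zeta,U)-Bh_es'_e)\,b_e$ to
$\zeta$. By \eqref{eq:expand}, Lemma \ref{lem:lyap} and Cauchy--Schwarz,
\begin{equation}\label{eq:drift2}
\cA\cE\le-\beta_*\|\zeta\|^2-4\varkappa k\|J^L\|^2
+2\Big|\sum_e(s_e'-2)h_eJ_e\Big|+C\|hs'\|\,\|\zeta\|+C\|hs'\|^2 .
\end{equation}
We show that the last three terms are $o(\|\zeta\|^2)$.

Let $\partial h$ denote the collection of differences of $h$ between an edge and
its translates by the vectors $\mathbf e_j$, and likewise for $J$. On the segment we
set $h=J=0$ on the fictitious edges $(0,1)$ and $(N,N+1)$, in agreement with the
formula for $\varphi_p$. We have $k\le(L/N)^2$ and $\|J\|\le CN\|\zeta\|$. Applying
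Cauchy--Schwarz to the $O(L^d)$ modes of $h$, and Parseval's identity to
$\partial J$, we get
\[
\|h\|_\infty\le\frac{CL^{d/2+2}}{N\sqrt n}\|\zeta\|,\qquad
\|\partial h\|_\infty\le\frac{CL^{d/2+3}}{N^2\sqrt n}\|\zeta\|,\qquad
\|\partial J\|\le C\|\zeta\| .
\]
For an active pair, $H(\eta')\le2H(\eta)+2H(\zeta)\le CnN^{3/2}$. Hence also
$\|s'\|^2\le C(n+H(\eta'))\le CnN^{3/2}$. Since $L^{d/2+3}=N^{1/8}$, we obtain
\[
\|hs'\|\le\|h\|_\infty\|s'\|\le CN^{-1/8}\|\zeta\| .
\]
Next, let $\psi(x):=\sum_{e\ni x}h_eJ_e$. By Cauchy--Schwarz in Fourier variables,
\begin{align*}
\Big|\sum_e(s'_e-2)h_eJ_e\Big|&=|\langle\eta'-\ind,\psi\rangle|
\le\sqrt{H(\eta')}\,\|\nabla\psi\|\\
&\le C\sqrt n\,N^{3/4}\big(\|h\|_\infty\|\partial J\|+\|\partial h\|_\infty\|J\|\big)
\le CN^{-1/8}\|\zeta\|^2 .
\end{align*}
Thus \eqref{eq:drift2} gives
$\cA\cE\le-\frac{\beta_*}2\|\zeta\|^2-4\varkappa k\|J^L\|^2$. By \eqref{eq:J},
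$k\|J-J^L\|^2\le C\|\zeta\|^2$. Therefore $\cA\cE\le-ck\|J\|^2$, which proves
\eqref{eq:drift}.

\smallskip
\emph{Step 4: the hitting time.} Write $\cE_r:=\cE(\eta'_r-\eta_r)$, a nonnegative
supermartingale. We may assume $\cE_0\le N^2$, as otherwise \eqref{eq:close} is
trivial. The function
\[
\Psi(u):=2N\sqrt u+2(N/L)^2\log(1+ue^L)
\]
is concave and increasing, and $\Psi'(\cE)\ge1/(k\cE)$ for active pairs. By
concavity and Step 3, $\cA\Psi(\cE)\le-c\,\ind_{\rm active}$. So the expected total
time for which the pair is active is at most
\[
C\Psi(\cE_0)\le CN\sqrt{\cE_0}+CN^2/L .
\]
If $\cE_r>e^{-L}$ for all $r\le t$, then one of the following events occurs.
\begin{itemize}
\item The pair is active for a time at least $t/2$. This has probability at most
$C\sqrt{\cE_0}/(\delta N)+C/(\delta L)$.
\item We have $\sup_r\cE_r>N^2$. This has probability at most
$\cE_0/N^2\le\sqrt{\cE_0}/N$.
\item We have $H(\eta_r)>nN^{3/2}$ for a time at least $t/2$. The probability of
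this event is a function of $\eta$ only. By Lemma \ref{lem:moments}, its
$\pi$-mean is at most $2\pi(H>nN^{3/2})\le CN^{-1/2}$.
\end{itemize}
Once $\cE_r\le e^{-L}$, the conditional probability that $\cE_t>e^{-L/2}$ is at most
$e^{-L/2}$. Finally, $\cE_t\le e^{-L/2}$ implies
$\|\eta_t'-\eta_t\|_1\le C\sqrt n\,e^{-L/4}\le\eps$. This proves \eqref{eq:close}.
\end{proof}

\subsection{Exact coalescence}
For the last stage we adapt the non-Markovian coupling of Smith \cite{Smith}.

\begin{proposition}\label{pr:exact}
There is a negligible $R_N$ such that
$\|P_t(\eta,\cdot)-P_t(\eta',\cdot)\|_\TV\le R_N(\eta)$ whenever
$\|\eta'-\eta\|_1\le\eps$.
\end{proposition}

\begin{proof}
Condition on the sequence $e_1,\dots,e_M$ of edges ringing in $[0,t]$, and assume
that it contains every edge. This fails with probability at most $|E|e^{-t}$. Let
$\cP_j$ be the partition of $V$ into the connected components of the graph with
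edges $e_{j+1},\dots,e_M$. Then $\cP_0=\{V\}$, and $\cP_M$ consists of singletons.
Call $j$ \emph{critical} if $\cP_j\ne\cP_{j-1}$. There are $n-1$ critical indices.

The first copy uses independent variables $U_j\sim\nu_{e_j}$. We choose the
variables $U_j'$ of the second copy so that the difference $\zeta_j$ after $j$
updates satisfies
\begin{equation}\label{eq:inv}
\sum_{z\in S}\zeta_j(z)=0\quad\text{and}\quad\sum_{z\in S}|\zeta_j(z)|\le\eps,
\qquad S\in\cP_j .
\end{equation}
This holds for $j=0$, and for $j=M$ it means that the copies coincide.

If $j$ is not critical, both endpoints of $e_j$ lie in one class of $\cP_j$, and the
choice $U'_j=U_j$ preserves \eqref{eq:inv}. If $j$ is critical and $e_j=(x,y)$, a
class of $\cP_{j-1}$ splits into $S\ni x$ and $S'\ni y$. Let $s$ and $s'$ be the
energies of the two copies on $e_j$, and set
\[
\Sigma:=\sum_{z\in S\setminus\{x\}}\zeta_{j-1}(z),\qquad
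U_j':=\frac{sU_j-\Sigma}{s'} .
\]
Then $\zeta_j(x)=-\Sigma$, so $\zeta_j$ sums to zero on $S$, and hence on $S'$. By
\eqref{eq:inv} at step $j-1$, we have
$|\Sigma|\le\sum_{z\in S'\cup\{x\}}|\zeta_{j-1}(z)|$. Thus
\[
\sum_{z\in S}|\zeta_j(z)|\le\sum_{z\in S\cup S'}|\zeta_{j-1}(z)|\le\eps,
\]
and the same argument applies to $S'$. We use this rule only as long as
$s\ge\sqrt\eps$ at every critical index. Otherwise we declare failure and take
$U'=U$ from then on. The value $U_j'$ may fall outside $[0,1]$; this is harmless,
since \eqref{eq:update} makes sense for all real $U$.

It remains to compare the law of $(U'_j)$ with the product law. At a critical index,
given the earlier variables, $U_j'=a_jU_j+a_j'$ with $|a_j-1|\le2\sqrt\eps$ and
$|a'_j|\le2\sqrt\eps$. Mollify $f_i$ at scale $\eps^{1/4}$. By \eqref{eq:holder},
this changes it by at most $C\eps^{\vartheta/4}$ in $L^1$. The mollified density has
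bounded support and a derivative of $L^1$-norm at most $C\eps^{-1/4}$, so the
affine map changes it by at most $C\eps^{1/4}$. Hence the conditional law of $U'_j$
is within $C\eps^{\vartheta/4}$ of $\nu_{e_j}$, and the law of the whole sequence is
within $Cn\eps^{\vartheta/4}$ of the product law.

Bounding the probability of failure by the expected number of rings with
$s<\sqrt\eps$, we may take
\[
R_N(\eta):=|E|e^{-t}+Cn\eps^{\vartheta/4}
+\int_0^t\sum_e\P_\eta\big(s_e(\eta_r)<\sqrt\eps\big)\dd r .
\]
By Lemma \ref{lem:neg}, the last term has $\pi$-mean at most $Cnt\,\eps^{a/2}$. Since
$\eps$ decays faster than any power of $N$, the function $R_N$ is negligible.
\end{proof}

\subsection{Proof of Theorem \ref{th:reg}}
If $R_N$ is negligible, so is $P_tR_N$, by stationarity. Propositions
\ref{pr:control} and \ref{pr:exact} therefore give
\[
\|P_{2t}(\eta,\cdot)-P_{2t}(\eta',\cdot)\|_\TV
\le C\sqrt\delta+\frac{C\sqrt{\cE(\eta'-\eta)}}{\delta N}+R_N(\eta)
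\]
for a negligible $R_N$. Apply this bound to the pair obtained after running the
synchronous coupling for a time $t$, and take expectations. Jensen's inequality and
Lemma \ref{lem:short} yield \eqref{eq:reg}. \qed

\section{Proofs from Section \ref{sec:mixing}}\label{sec:proofs}

It suffices to show that every subsequence has a further subsequence along which the
claimed limits hold. By Lemma \ref{lem:moments}, we may thus assume that
$v_p\to\bar v_p>0$ for every $p$. Recall the Gaussian laws $\bar\Gamma_K$ from
\eqref{eq:clt2}.

\subsection{From Fourier modes to total variation}

\begin{lemma}\label{lem:transfer}
Let $\mu_N$ be probability measures on $\Omega$ under which $(X_p)_{|p|\le K}$
converges in law to some $\Gamma_K$, for every $K$. Assume that, for some
$C_1<\infty$ and all $p$,
\begin{equation}\label{eq:apriori}
\E_{\mu_N}|\hat\eta(p)|^2\le C_1|p|^2,\qquad\E_{\mu_N}H\le C_1nN\log N .
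\end{equation}
Set $\Delta:=\sup_K\|\Gamma_K-\bar\Gamma_K\|_\TV$. Then, for every $\delta\in(0,1)$,
\[
\liminf_{N\to\infty}\|\mu_N-\pi\|_\TV\ge\Delta,\qquad
\limsup_{N\to\infty}\|\mu_NP_{3\delta\trel}-\pi\|_\TV\le\Delta+C\sqrt\delta,
\]
where $C$ does not depend on $C_1$ or on $\delta$.
\end{lemma}

\begin{proof}
The TV distance decreases under projections and is lower semicontinuous under weak
convergence. Together with \eqref{eq:clt2}, this gives the lower bound.

For the upper bound, fix $K$ and $u>0$. By Skorokhod's representation theorem,
$\mu_N$ can be coupled with $\Gamma_K$ so that $(X_p)_{|p|\le K}$ differs from the
$\Gamma_K$-distributed vector by $o(1)$ in probability. The same holds for $\pi$ and
$\bar\Gamma_K$. Glue these two couplings with an optimal coupling of $\Gamma_K$ and
$\bar\Gamma_K$. We obtain $\eta\sim\pi$ and $\eta'\sim\mu_N$ such that, with
$\zeta=\eta'-\eta$, the event
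\[
G:=\Big\{\sum_{|p|\le K}|\hat\zeta(p)|^2\le u\Big\}
\]
has probability at least $1-\Delta-o(1)$.

Bound $\|P_{3\delta\trel}(\eta,\cdot)-P_{3\delta\trel}(\eta',\cdot)\|_\TV$ by
\eqref{eq:reg} on $G$, and by $1$ outside $G$. By \eqref{eq:apriori} and Lemma
\ref{lem:moments}, $(\log N)^d\,\E H(\zeta)=o(nN^2)$. Jensen's inequality then gives
\[
\limsup_{N\to\infty}\|\mu_NP_{3\delta\trel}-\pi\|_\TV\le\Delta+C\sqrt\delta
+\frac C\delta\Big(u+C(1+C_1)\sum_{|p|>K}|p|^2e^{-c\delta|p|^2}\Big)^{1/2}.
\]
Now let $u\to0$ and $K\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{th:cutoff} and \ref{th:flat}}

\begin{proof}[Proof of Theorem \ref{th:cutoff}]
For all $\eta\in\Omega$ and all $p$, we have $|\hat\eta(p)|^2\le2n$. On the torus,
$|\hat\eta(p)|^2\le n$, with equality for all $p$ when the energy sits at a single
site. On the segment, $|\hat\eta(1)|^2/n\to2$ when the energy sits at an endpoint.
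With Lemma \ref{lem:moments}, this shows that $c\le\sup_\eta\rho(\eta)\le C$, and
that $\sup_\eta\rho(\eta)^2\to2d\alpha$ when the $\beta_i$ are equal. Thus
\eqref{eq:worst} follows from \eqref{eq:profile}.

To prove \eqref{eq:profile}, take any sequence of initial conditions $\eta=\eta^{(N)}$.
We may assume that $\rho(\eta)\to\bar\rho$. Fix $w\in\R$ and let $t=\tmix+w\trel$, so
that $e^{-\gamma t}=e^{-w}n^{-1/2}$. Couple the process synchronously with a
stationary copy $\eta^\pi$, and write
\[
\eta_t=\eta_t^\pi+z_t+\xi_t,\qquad
\hat z_t(p)=e^{-\kappa_pt}\big(\hat\eta(p)-\hat\eta_0^\pi(p)\big),
\]
where $z_t$ is the mean of the difference given $\eta_0^\pi$. By \eqref{eq:basis},
$H(\eta-\eta_0^\pi)\le Cn^2N$. Hence, by \eqref{eq:noise2}, with constants $C_w$
depending on $w$,
\[
\E|\hat\xi_t(p)|^2\le C_w\lambda_pN\log N\le C_w|p|^2\,\frac{\log N}N,\qquad
\E H(\xi_t)\le C_wnN\log N .
\]
Moreover, $|\hat z_t(p)|\le C_w$ and $H(z_t)\le C_wnN$. Together with Lemma
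\ref{lem:moments}, these bounds show that $\mu_N:=P_t(\eta,\cdot)$ satisfies
\eqref{eq:apriori}.

For fixed $p$, both $\hat\xi_t(p)$ and $e^{-\kappa_pt}\hat\eta_0^\pi(p)$ tend to zero
in $L^2$. The deterministic term $e^{-\kappa_pt}\hat\eta(p)$ tends to zero if
$|p|>1$, because then $\lambda_p\ge2\gamma$. If $|p|=1$, it has modulus
$e^{-w}|\hat\eta(p)|/\sqrt n$, and converges along a further subsequence. By
\eqref{eq:clt2}, Lemma \ref{lem:transfer} applies, with $\Gamma_K$ a translate of
$\bar\Gamma_K$ by a vector $(y_p)$ such that
\[
\sum_py_p^2/\bar v_p=e^{-2w}\bar\rho^{\,2}.
\]
The formula for the TV distance between Gaussian laws with the same covariance gives
\[
\Delta=\Delta(w):=\erf\big(e^{-w}\bar\rho/\sqrt8\big).
\]
This value does not depend on the further subsequence. Apply the lower bound of
Lemma \ref{lem:transfer} with parameter $w$, and the upper bound with parameter
$w-3\delta$. All limit points of $\mathbf d^\eta(\tmix+w\trel)$ then lie between
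$\Delta(w)$ and $\Delta(w-3\delta)+C\sqrt\delta$. Letting $\delta\to0$ proves
\eqref{eq:profile}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Use the same coupling, with $\eta=\ind$ and $t=\tau\trel$. In this case
$z_t=\ind-\E[\eta_t^\pi\mid\eta_0^\pi]$, so
\[
\eta_t-\ind=\big(\eta^\pi_t-\E[\eta^\pi_t\mid\eta^\pi_0]\big)+\xi_t .
\]
By \eqref{eq:noise2} and $\E_\pi H\le CnN$,
\[
\E|\hat\xi_t(p)|^2\le C\lambda_pN\le C|p|^2/N,\qquad\E H(\xi_t)\le CnN .
\]
Hence $P_t(\ind,\cdot)$ satisfies \eqref{eq:apriori}, and its slow modes converge to
the Gaussian law in \eqref{eq:clt1}. Dividing the coordinate $X_p$ by
$\sqrt{\bar v_p}$ shows that $\Delta=D(\tau)$ in Lemma \ref{lem:transfer}. As before,
for small $\delta$, all limit points of $\mathbf d^\ind(\tau\trel)$ lie between
$D(\tau)$ and $D(\tau-3\delta)+C\sqrt\delta$. The continuity of $D$ concludes the
proof.
\end{proof}

\end{document}
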